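\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{nntheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathsf{D}}
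\newcommand{\RR}{\mathsf{R}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title{The Center of Quantum Reduction:\\ Duflo's Conjecture for Reductive Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Duflo's conjecture for all reductive pairs of linear algebraic groups: if $\h$ has an $H$-invariant complement in $\g$, then the center of the quantum reduction $(U\g/U\g\,\h)^H$ is isomorphic to the Poisson center of the classical reduction $S(\g/\h)^H$. Neither group has to be reductive, and the invariants need not be finitely generated or separate generic orbits. The isomorphism is obtained by degenerating the pair to one with a generically locally free action and by solving Artin--Schreier equations in large characteristic. Finally, we apply the result to the invariants of arbitrary groups in enveloping algebras and in Weyl algebras.
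\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this paper is to show that, for linear Poisson structures, quantization commutes with reduction on the level of centers, without any freeness or properness of the action. The question comes from deformation quantization. Kontsevich \cite{Kon} associates to every Poisson manifold a star product whose center is isomorphic to the algebra of formal Casimir functions. For the dual of a Lie algebra this recovers Duflo's theorem \cite{Duf77}. In the presence of a Hamiltonian action, the BRST construction \cite{BHW} yields a star product on the reduced space. Esposito, Kraft and Schnitzer \cite{EKS} describe this reduction by an $L_\infty$-morphism, in order to compare it with Kontsevich's quantization of the reduced space. They assume that the action is free and proper on the zero level. If the reduced space is singular, there is no formality theorem to compare with. One can still ask whether its consequence for centers survives: is the center of the quantum reduction isomorphic to the Poisson center of the classical one?

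For linear Poisson structures this is a conjecture of Duflo \cite{Duf86}. Let $G$ be a complex linear algebraic group and $H$ a closed subgroup. The restriction $\g^*\to\h^*$ is a momentum map for the action of $H$, with zero level $\h^\perp$. The classical and the quantum reduction are
\begin{equation}\label{eq:defs}
 \RR=S(\g/\h)^H,\qquad \DD_\lambda=\bigl(U\g/U\g\,\h_\lambda\bigr)^H,\qquad \h_\lambda=\{x-\lambda(x)\mid x\in\h\}.
\end{equation}
Here $\lambda\in\h^*$ is \emph{toral}, by which we mean a complex linear combination of differentials of algebraic characters of $H$. The algebra $\DD_\lambda$ consists of the invariant twisted differential operators on $G/H$, see \cite{Koo}. Operators on functions correspond to $\lambda=0$, and operators on densities to the multiples of $\tr_{\g/\h}\ad$. At the zero level, Duflo's conjecture states that for half-densities the center of $\DD_\lambda$ is isomorphic to the Poisson center of $\RR$.

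The pair $(G,H)$ is called \emph{reductive} if $\g=\h\oplus\m$ with an $H$-invariant subspace $\m$. This does not require $G$ or $H$ to be a reductive group. For such pairs the conjecture is formulated, with $\lambda=0$, in \cite[Section~4]{Gri}, where it is described as largely open. The case of reductive groups $G$ and $H$ is due to Knop \cite{Kno}, see also Losev \cite{Los}. Rybnikov \cite{Ryb} treated extensions of compact groups by Heisenberg groups, and obtained an isomorphism of localized centers for a class of Riemannian spaces. For symmetric pairs the statement is Torossian's polynomial conjecture \cite{Tor}, which was established for solvable and for certain quadratic pairs in \cite{Rou,AM,CT}.

A general reductive pair presents a further difficulty. The algebra $\RR$ need not be finitely generated, and it can be much smaller than the field of rational invariants. Its Casimirs are then not functions of coadjoint orbits. For example, let $\m=\langle h,x,y\rangle$ be the ideal with $[h,x]=x$, $[h,y]=-y$, $[x,y]=0$, and let $H=\C^\times$ rescale $x$ and $y$. Then $\RR=\C[h]$, but $h$ does not Poisson commute with the invariant $x/y$. Thus the orbit method for $G$ cannot be applied directly. Our construction has the following steps:
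\begin{itemize}
\item We degenerate $(G,H)$ in a family over an affine variety with an action of a general linear group. At the boundary of this family, Luna's theorem \cite{Lun} and a Harish-Chandra morphism produce a new pair whose action is generically locally free and whose generic orbits are separated, up to finite ambiguity, by elements of $\RR$.
\item For the new pair, polarizations provide \emph{action variables} $a_1,\dots,a_l$ in which all Casimirs of $\RR$ are polynomial.
\item In large characteristic, the generic center of the quantum algebra is generated over the $p$-center by $p$-th roots and by solutions of $\alpha_i^p-\alpha_i=a_i$. This gives multiplicative rational lifts of the Casimirs.
\item We show that these lifts are integral over the $p$-center. Hence they have no poles, and we can return to characteristic zero.
\end{itemize}
In this way we get the following result (Theorem~\ref{thm:main}):

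\begin{nntheorem}
Let $(G,H)$ be a reductive pair of complex linear algebraic groups and let $\lambda$ be toral. Then there is an isomorphism of algebras
\[
 \phi\colon Z(\RR)\longrightarrow Z(\DD_\lambda)
\]
from the Poisson center of the classical reduction to the center of the quantum reduction, such that $\phi(P)$ has principal symbol $P$ for every homogeneous $P$.
\end{nntheorem}

In particular, $\DD_\lambda$ is commutative if and only if $\RR$ is Poisson commutative. The theorem also applies to invariants of groups that are subject to no condition at all, see Corollaries~\ref{cor:centralizer} and~\ref{cor:weyl}:

\begin{nntheorem}
Let $\g$ be an algebraic Lie algebra and $\mathfrak k\subseteq\g$ any subalgebra. Then $Z((U\g)^{\mathfrak k})\cong Z((S\g)^{\mathfrak k})$. Likewise, for any subgroup $\Sigma\subseteq \mathrm{Sp}(W)$, the center of the $\Sigma$-invariants in the Weyl algebra of $W$ is isomorphic to the Poisson center of $(SW)^\Sigma$.
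\end{nntheorem}

We do not treat non-algebraic Lie algebras, non-zero classical levels, or pairs without an invariant complement. Our proof gives no closed formula for $\phi$.

Several tools are taken from earlier work. Reduction modulo $p$ was used in the orbit method by Mathieu \cite{Mat}, and for generic representations of algebraic Lie algebras in \cite{MST}. The Artin--Schreier map in Hamiltonian reduction appears in \cite{BFG}, and the restricted power on a Poisson algebra in \cite{BK}. The last step of the proof is the usual argument for lifting maximal orders \cite{VV}, and the passage to fixed points follows Luna and Richardson \cite{LR}.

The paper is organized as follows: Section~\ref{sec:prelim} fixes the conventions on symbols and on reduction modulo $p$. In Section~\ref{sec:lifting} we prove a general criterion for lifting Casimirs. Its hypotheses are verified by means of the degeneration in Section~\ref{sec:degeneration} and the action variables in Section~\ref{sec:action}. Section~\ref{sec:comparison} contains the comparison of the two centers and its consequences. In Appendix~\ref{sec:cayley} we construct a Cayley map for arbitrary linear algebraic groups, which keeps the degenerate Lie algebras algebraic.

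\section{Preliminaries}\label{sec:prelim}

\subsection{Symbols and Duflo Maps}

Let $A$ be a $\C$-algebra with an increasing filtration by finite-dimensional subspaces $A_{\le d}$, $d\geq0$, such that $R=\gr A$ is commutative. We write $\sigma$ for the principal symbol, $Z(A)$ for the center of $A$ and $Z(R)$ for the Poisson center of $R$. For a reductive pair, symmetrization identifies $S\m$ equivariantly with $U\g/U\g\,\h_\lambda$. Hence $\gr\DD_\lambda=\RR$ as Poisson algebras.

\begin{definition}
A \emph{Duflo map} for $A$ is an algebra morphism $\phi\colon Z(R)\to Z(A)$ with $\sigma(\phi(P))=P$ for all homogeneous $P$. A \emph{Duflo map up to order $d$} is a linear map $\phi\colon Z(R)_{\le d}\to A_{\le d}$ with the same property of symbols, such that $\phi(P)$ commutes with $A_{\le d}$ and $\phi(PP')=\phi(P)\phi(P')$ for $\deg P+\deg P'\le d$.
\end{definition}

\begin{lemma}\label{lem:compact}
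A Duflo map is an isomorphism. It exists as soon as there are Duflo maps up to every order.
\end{lemma}
\begin{proof}
The symbol of a central element is a Casimir, so the first statement follows by induction on the degree. The conditions on a Duflo map are countably many polynomial equations in countably many matrix coefficients. By assumption every finite subsystem has a solution. Since $\C$ is uncountable, the Nullstellensatz holds for countably generated algebras, and the whole system has a solution.
\end{proof}

A \emph{graded field} is a finitely generated field $\K$ given as the fraction field of a $\mathbb Z$-graded domain. Its non-zero elements have a degree and a leading term. The leading terms span the subring $\gr\K$ generated by the homogeneous elements of $\K$. Over $\C$, a subfield that is stable under scaling is graded, and so is the Galois closure of a finite graded extension.

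If a finite-dimensional $\K$-vector space is filtered by assigning degrees to a basis, Gaussian elimination shows that the dimension of any subspace equals the rank of the module of its symbols. We also use that elements of a field with commuting derivations are linearly independent over the constants if and only if one of their generalized Wronskians is non-zero.

\subsection{Reduction Modulo $p$}

Finitely many objects of finite type over $\C$ are defined over a finitely generated subring $\Bbbk\subset\C$. A \emph{reduction} is the base change along a morphism $\Bbbk\to\Fp$, and we indicate it by an index $p$. A finitely generated field is reduced by reducing a model of it. By Chebotarev's theorem, every $\Bbbk$ has reductions with arbitrarily large $p$. A statement holds in \emph{almost all reductions} if it holds in all of them once $\Bbbk$ is large enough. Note that all complex constants in our arguments are mapped to the prime field.

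Almost all reductions preserve irreducibility, normality, dimensions, degrees, separability and regularity of field extensions, and finitely many given divisorial valuations. They preserve the equality $\gr A=R$ if $R$ is finitely generated. Conversely, a finite system of polynomial equations that is solvable in almost all reductions is solvable over $\C$.

Let $\g$ be a restricted Lie algebra that is a projective module over an $\Fp$-algebra $\OO$. The \emph{$p$-center} is the image of the ring morphism
\begin{equation}\label{eq:pcenter}
 \Psi\colon S\g\longrightarrow Z(U\g),\qquad \Psi(b)=b^p\quad(b\in\OO),\qquad \Psi(x)=x^p-x^{[p]}\quad(x\in\g).
\end{equation}
One has $\sigma(\Psi(r))=r^p$ for homogeneous $r$. The reduction of a toral $\lambda$ satisfies $\lambda(x^{[p]})=\lambda(x)^p$. Therefore $\Psi(\h)$ annihilates $U\g/U\g\,\h_\lambda$, which becomes a module over $S(\g/\h)$ via $\Psi$.

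\section{Lifting of the Casimirs}\label{sec:lifting}

In this section $A$ is a filtered algebra as above such that $R=\gr A$ is a finitely generated normal domain. We denote by $K$ the fraction field of $R$ and by $F$ the Poisson center of $K$, so that $Z(R)=R\cap F$.

\begin{definition}\label{def:admissible}
We call $A$ \emph{admissible} if the following conditions hold:
\begin{itemize}
\item[(A1)] In almost all reductions there is a ring morphism $\Psi\colon R_p\to Z(A_p)$ with $\sigma(\Psi(r))=r^p$ for homogeneous $r$.
\item[(A2)] There are a graded extension $\K$ of $K$, a graded subfield $E\subseteq\K$ and elements $a_1,\dots,a_l\in\K$, homogeneous of degree one and algebraically independent over $E$, such that $L=E(a_1,\dots,a_l)$ is a finite extension of $F$ and $Z(R)\subseteq E[a_1,\dots,a_l]$.
\item[(A3)] Put $Q_\K=A_p\otimes_{R_p}\K_p$, where $R_p$ acts on $A_p$ via $\Psi$, and write $\Psi(x)=1\otimes x$ for $x\in\K_p$. In almost all reductions, the center of $Q_\K$ contains a $p$-th root of $\Psi(b)$ for every $b\in E_p$, and elements $\alpha_i$ with $\alpha_i^p-\alpha_i=\Psi(a_i)$.
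\end{itemize}
\end{definition}

\begin{theorem}\label{thm:criterion}
An admissible algebra has a Duflo map.
\end{theorem}

The proof occupies the rest of this section. All statements in characteristic $p$ refer to almost all reductions.

\subsection{Rational Lifts}\label{sec:rational}

The ring $R_p$ is finite over its $p$-th powers, of rank $p^{\dim R}$. Hence $A_p$ is a finite $\Psi(R_p)$-module, and comparing Hilbert functions shows that it has the same rank. Choose homogeneous elements of $R_p$ that form a basis of $K_p$ over $K_p^p$. Their lifts to $A_p$ are independent, hence a basis of $Q_\K$ over $\K_p$. Giving $\Psi(x)$ the degree $p\deg x$, we obtain a multiplicative filtration of $Q_\K$. Since $\K_p$ is separable over $K_p$, its associated graded ring embeds into $\gr\K_p$ by
\[
 \sigma(u\otimes x)=\sigma(u)\,\sigma(x)^p .
\]
Thus $Q_\K$ is a division algebra of dimension $p^{\dim R}$ over $\K_p$, in which commutators lower the degree.

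By (A3), the element $b\in E_p$ determines a unique central $q(b)$ with $q(b)^p=\Psi(b)$. Put $q(a_i)=\alpha_i$. The defining equations give $\sigma(q(b))=\sigma(b)$ and $\sigma(\alpha_i)=a_i$. We therefore get an embedding of fields
\begin{equation}\label{eq:q}
 q\colon L_p\longrightarrow Z(Q_\K),\qquad q\circ\psi=\Psi,
\end{equation}
which preserves degrees and symbols. Here $\psi$ is the endomorphism of $L_p$ with
\begin{equation}\label{eq:psi}
 \psi(b)=b^p\quad(b\in E_p),\qquad \psi(a_i)=a_i^p-a_i .
\end{equation}
The possible choices of $q$ form an affine space over $\Fp^l$.

We may assume that $\K$ is a finite Galois extension of $K$. Indeed, let $K_1$ be the algebraic closure of $K$ in $\K$. Then $\K_p$ is regular over $K_{1,p}$, so $Z(Q_{K_1})$ is algebraically closed in $Z(Q_\K)=Z(Q_{K_1})\otimes_{K_{1,p}}\K_p$. Thus $q$ takes values in $Z(Q_{K_1})$, and we replace $\K$ by the Galois closure of $K_1$. Let $\Gamma$ be its Galois group.

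Denote by $\partial_i=\partial/\partial a_i$ the $E$-linear derivations of $L$. For homogeneous $P\in F$ we put
\[
 P^{[p]}=\sum_{i=1}^l a_i\,(\partial_iP)^p\in L_p .
\]

\begin{lemma}\label{lem:power}
If $P=r/s\in F$ with homogeneous $r,s\in R$, then $s^{2p}P^{[p]}\in R_p$.
\end{lemma}
\begin{proof}
Let $e=\deg r$, $e'=\deg s$, and let $\hat r,\hat s\in A_p$ be lifts. Then $q(P)\hat s=\hat r+\varepsilon$ with $\deg\varepsilon\le e-1$. By Jacobson's formula, $(\hat r+\varepsilon)^p-\hat r^p-\varepsilon^p$ is a combination of commutators of length $p$ that contain $\varepsilon$. These have degree at most $pe-1-(p-1)$. As $q(P)$ is central, $q(P)^p\hat s^p-\hat r^p$ has degree at most $pe-p$. Consequently
\[
 q\bigl(P^p-\psi(P)\bigr)\,\hat s^p\,\Psi(s)\equiv \hat r^p\,\Psi(s)-\hat s^p\,\Psi(r)
\]
modulo elements of degree at most $p(e+e')-p$. By Taylor's formula, $P^p-\psi(P)$ equals $P^{[p]}$ up to terms of lower degree. If $P^{[p]}\neq0$, the left hand side thus has degree $p(e+e')-p+1$ and symbol $s^{2p}P^{[p]}$. The right hand side lies in $A_p$, and the claim follows.
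\end{proof}

\subsection{Descent}

Let $\widetilde F$ be the algebraic closure of $F$ in $\K$. It is stable under $\Gamma$, and the $\partial_i$ extend to it. Their common kernel is the algebraic closure $E_1$ of $E$ in $\K$.

\begin{lemma}\label{lem:linear}
The group $\Gamma$ preserves $E_1$ and the $\C$-linear span of $a_1,\dots,a_l$.
\end{lemma}
\begin{proof}
Let $g\in\Gamma$, let $P\in F$ be homogeneous and put $u_i=\partial_iP$. By Lemma~\ref{lem:power} the element $P^{[p]}$ is $\Gamma$-invariant, i.e.
\begin{equation}\label{eq:invariant}
 \sum_i a_i\,u_i^p=\sum_i g(a_i)\,g(u_i)^p .
\end{equation}
Applying $\partial_j$ gives $u_j^p=\sum_i m_{ij}\,g(u_i)^p$ with $m_{ij}=\partial_j g(a_i)$. Since $L$ is finite over $F$, there are $l$ choices of $P$ whose vectors $(u_1,\dots,u_l)$ are linearly independent. Hence $m_{ij}$ is a $p$-th power in almost all reductions. So its differential vanishes and $m_{ij}\in\C$.

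Constants reduce to $\Fp$, and we obtain $u_j=\sum_i m_{ij}\,g(u_i)$. This means $\partial_j=\sum_i m_{ij}\,g\partial_ig^{-1}$ on $F$, hence on $\widetilde F$. The matrix $(m_{ij})$ is then invertible and $g(E_1)=E_1$. Substituting the formula for $u_j$ into \eqref{eq:invariant} yields $g(a_i)=\sum_j m_{ij}a_j$.
\end{proof}

We replace $E$ by $E_1$. Condition (A3) remains true, since $E_{1,p}$ is generated by $E_p$ and $p$-th powers. Now $\Gamma$ acts on $L_p$ and commutes with $\psi$. It therefore acts by $q\mapsto gqg^{-1}$ on the affine space of choices for $q$. For $p\nmid|\Gamma|$ there is a fixed point, and from now on $q$ is equivariant. In particular,
\begin{equation}\label{eq:descent}
 q(F_p)\subseteq Z(Q_\K)^\Gamma=Z(Q_K).
\end{equation}

\subsection{Removal of the Poles}

Let $\nu$ be a discrete valuation of $\K$ lying over a homogeneous prime of height one of $R$. We call the $a_i$ \emph{adapted} to $\nu$ if, for every $n$, those with $\nu(a_i)=n$ are linearly independent over $\C$ modulo the elements of value greater than $n$. This can be achieved by a linear change of the $a_i$. Such a change does not affect $\psi$ or $P^{[p]}$, again because constants reduce to $\Fp$.

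\begin{lemma}\label{lem:valuation}
Assume that $\nu$ takes a negative value on $E[a_1,\dots,a_l]$.
\begin{itemize}
\item[(i)] One has $\nu(\partial_ix)\ge\nu(x)$ for all $x\in L$ and all $i$.
\item[(ii)] If the $a_i$ are adapted and $\nu(a_i)<0$, then $\nu(\partial_iP)>0$ for all homogeneous $P\in Z(R)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\OO_F\subseteq\OO_L$ be the valuation rings of $\nu$ in $F$ and $L$. A homogeneous $P\in\OO_F$ has the form $r/s$ with homogeneous $r,s\in R$ and $\nu(s)=0$. Lemma~\ref{lem:power} gives $\nu(P^{[p]})\ge0$. The derivation $\partial_i$ lowers $\nu$ at most by a constant $c$ that does not depend on the reduction. Since $\partial_iP^{[p]}=(\partial_iP)^p$, we get $p\,\nu(\partial_iP)\ge-c$, and hence $\nu(\partial_iP)\ge0$. As $\nu$ is invariant under scaling, $\OO_F$ is a localization of the ring generated by its homogeneous elements. Thus $\partial_i\OO_F\subseteq\OO_L$.

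For (i) we pass to completions and choose a uniformizer $\tau$ of $L$. Then $\OO_L=\OO'[\tau]$ with $\OO'$ \'etale over $\OO_F$, so $\partial_i\OO'\subseteq\OO_L$. Put $n=\nu(\partial_i\tau/\tau)$ and suppose $n<0$. Expanding a unit $u$ in powers of $\tau$ shows $\nu(\partial_iu)>n$. Hence $\nu(\partial_ix/x)=n<0$ for every $x\in L^\times$ with $\nu(x)\ne0$. By assumption there is, however, an $x\in E\cup\{a_1,\dots,a_l\}$ with $\nu(x)<0$, and for it $\partial_ix\in\{0,1\}$. This is a contradiction. So $n\ge0$, which implies (i).

For (ii), put $u_i=\partial_iP\in\OO_L$ and suppose that the set $J$ of indices with $\nu(a_i)<0$ and $\nu(u_i)=0$ is not empty. Let $J_0\subseteq J$ consist of the indices for which $\nu(a_i)$ is minimal, and fix $j\in J_0$. For large $p$, the terms of $P^{[p]}$ with $i\notin J$ have no pole. Neither has $P^{[p]}$, whence
\[
 \sum_{i\in J_0}\overline{a_i/a_j}\;\overline{u_i}^{\,p}=0
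\]
in the reduction of the residue field. The residues of the $a_i/a_j$ are linearly independent over $\C$. One of their Wronskians is therefore non-zero in almost all reductions, so they are independent over the $p$-th powers. This contradicts $\overline{u_i}\neq0$.
\end{proof}

\begin{proposition}\label{prop:integral}
For homogeneous $P\in Z(R)$, the element $q(P)$ is integral over $\Psi(R_p)$.
\end{proposition}
\begin{proof}
By (A2), $P$ is a polynomial in the $a_i$. From $\alpha_i^p=\Psi(a_i)+\alpha_i$ and Taylor's formula we get the finite sum
\begin{equation}\label{eq:taylor}
 q(P)^p=\sum_{\gamma\in\mathbb N^l}\frac{1}{\gamma!}\,\alpha^\gamma\,\Psi(\partial^\gamma P).
\end{equation}
Let $w$ be a valuation of $Z(Q_\K)$ such that $\nu=w\circ\Psi$ lies over a prime of height one of $R_p$. Since $R_p$ is normal, it suffices to show $w(q(P))\ge0$ for all such $w$. The equation for $\alpha_i$ gives
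\begin{equation}\label{eq:alpha}
 w(\alpha_i)\ge\min\{0,\nu(a_i)/p\}.
\end{equation}
If none of the $a_i$ and $\partial^\gamma P$ has a pole at $\nu$, the claim follows from \eqref{eq:taylor}.

The remaining $\nu$ are the reductions of the finitely many pole valuations of these homogeneous elements in characteristic zero. Lemma~\ref{lem:valuation} applies to each of them. Choose adapted $a_i$, and change the $\alpha_i$ by the same matrix. Then $\nu(\partial^\gamma P)\ge0$ for all $\gamma$, and the inequality is strict if $\gamma_i>0$ for some $i$ with $\nu(a_i)<0$. By \eqref{eq:alpha}, every term of \eqref{eq:taylor} has non-negative value once $p$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $P\in Z(R)$ be homogeneous. By \eqref{eq:descent} and Proposition~\ref{prop:integral}, the subalgebra $A'=A_p[q(P)]$ of $Q_K$ is a finite $\Psi(R_p)$-module. Hence $\Psi(c)A'\subseteq A_p$ for some non-zero $c\in R_p$. For non-zero $x\in A'$ we obtain $\sigma(c)^p\sigma(x)^n\in R_p$ for all $n$. By normality, $\sigma(x)\in R_p$, and in particular $\deg x\geq0$. Subtracting a lift of $\sigma(x)$ and inducting on the degree shows $A'=A_p$.

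Thus $q(P)\in Z(A_p)$. For given $d$, the map $q$ therefore solves the equations of a Duflo map up to order $d$ in almost all reductions. These equations then have a solution over $\C$, and Lemma~\ref{lem:compact} completes the proof.
\end{proof}

\section{Degeneration to a Locally Free Action}\label{sec:degeneration}

We return to a reductive pair $(G,H)$ and a toral $\lambda=\sum_jc_j\,\mathrm d\chi_j$. The goal of this section is the following statement.

\begin{theorem}\label{thm:model}
For every $d$ there is a subalgebra $A\subseteq\DD_\lambda$ containing $(\DD_\lambda)_{\le d}$ such that $R=\gr A$ is finitely generated and normal and {\rm(A1)} holds. Moreover, there are a finitely generated field $k\supseteq\C$, connected linear algebraic groups $H'\subseteq G'$ over $k$, a toral $\lambda'$ and a filtered algebra morphism
\[
 \iota\colon A\longrightarrow (U\g'/U\g'\,\h'_{\lambda'})^{\h'}
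\]
with the following properties:
\begin{itemize}
\item[(a)] The generic stabilizer of $H'$ on $C=(\h')^\perp$ is finite.
\item[(b)] The map $\gr\iota\colon R\to k[C]$ is injective, and $k(C)^{H'}$ is finite over the fraction field $K$ of $R$.
\item[(c)] In almost all reductions, $\iota(\Psi(r))=\Psi(\gr\iota(r))\cdot1$ for all $r\in R_p$.
\end{itemize}
\end{theorem}

\subsection{A Family of Reductive Pairs}

By Lemma~\ref{lem:cayley} there is a conjugation equivariant regular map $\kappa\colon G\to\g$ with $\mathrm d_e\kappa=\mathrm{id}$. Choose a finite-dimensional subspace $V^*\subset\C[G]$ that is stable under left and right translations and contains the components of $\kappa$. We take it so large that the left translation action on $V$ is faithful and that each $\chi_j$ is a subquotient of its restriction to $H$. We use this action to regard $G$ as a subgroup of $\GG=\mathrm{GL}(V)$.

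Conjugation on $G$ gives a second representation $\varrho\colon G\to\GG$, with $\varrho(g)g'\varrho(g)^{-1}=gg'g^{-1}$. It fixes the evaluation $v_0\in V$ at the unit. The components of $\kappa$ define a $\varrho$-equivariant linear map $\kappa_V\colon V\to\g$ with $\kappa_V(xv_0)=x$ for $x\in\g$. Hence $X\mapsto\kappa_V(Xv_0)$ is a $\varrho$-equivariant projection of $\gl(V)$ onto $\g$. Composing it with $\g=\h\oplus\m$, we get $\varrho(H)$-invariant projections $\Pi_\h$ and $\Pi_\m$. Let $P_1,\dots,P_N\in S\m\subset S\gl(V)$ be a homogeneous basis of $\RR_{\le d}$ and consider the tuple of tensors
\[
 s_0=\bigl(\Pi_\h,\ \Pi_\m,\ \mathrm d\varrho\circ\Pi_\h,\ (\mathrm d\chi_j\circ\Pi_\h)_j,\ P_1,\dots,P_N\bigr).
\]
It is fixed by $\varrho(H)$. Let $\B$ be the normalization of the closure of the orbit $\GG s_0$. This is an affine $\GG$-variety with dense orbit $\GG s_0$.

The projections define an equivariant bundle of Lie subalgebras $\g_s=\h_s\oplus\m_s\subseteq\gl(V)$, $s\in\B$, together with characters $\lambda_s$ of $\h_s$ and linear maps $\varrho_s\colon\h_s\to\gl(V)$. By density, $[\h_s,\m_s]\subseteq\m_s$, and for $x\in\h_s$ the element $\varrho_s(x)$ stabilizes $s$ and acts on $\g_s$ as $\ad x$.

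\begin{lemma}\label{lem:algebraic}
For every geometric point $s$ of $\B$, the subalgebras $\g_s$ and $\h_s$ are algebraic and $\lambda_s$ is toral.
\end{lemma}
\begin{proof}
Write $s=\lim_{\varepsilon\to0}g(\varepsilon)s_0$, where $g(\varepsilon)$ is a point of $\GG$ with values in Laurent series. The special fiber of the flat closure of $g(\varepsilon)Gg(\varepsilon)^{-1}$ in $\GG$ is a group scheme of dimension $\dim G$. It is smooth in characteristic zero. Its Lie algebra contains $\g_s$, hence equals $\g_s$. The same applies to $\h_s$. The two subspaces of $V$ that exhibit $\chi_j$ as a subquotient have limits in the Grassmannians. These limits are $\h_s$-stable, and $\h_s$ acts on their quotient by the limit of $\mathrm d\chi_j$.
\end{proof}

Let $\Y$ be the total space of the dual of the bundle $(\m_s)$, and let $M$ be the $\OO(\B)$-module with fibers $M_s=U\g_s/U\g_s(\h_s)_{\lambda_s}$. We define
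\[
 A=M^\GG,\qquad R=\OO(\Y)^\GG .
\]
An invariant section is fixed by $\varrho_s(\h_s)$, so it is annihilated by $(\h_s)_{\lambda_s}$. Therefore $A$ is an algebra, acting on $M$ from the right. Since $\GG$ is reductive, $\gr A=R$, and $R$ is finitely generated and normal. Evaluation at $s_0$ embeds $A$ into $\DD_\lambda$ and $R$ into $\RR$. The image of $R$ contains $P_1,\dots,P_N$, so the image of $A$ contains $(\DD_\lambda)_{\le d}$.

\begin{lemma}
The algebra $A$ satisfies {\rm(A1)}, with $\Psi$ induced by \eqref{eq:pcenter}.
\end{lemma}
\begin{proof}
In almost all reductions, $\g_s$ and $\h_s$ are closed under $p$-th powers of matrices, since this holds on the dense orbit. By geometric reductivity over $\Bbbk$ \cite{Ses}, every $u\in\OO(\Y_p)^\GG$ satisfies $u^{p^n}\in R_p$ for some $n$. The function field of $\Y_p$ is separable over $K_p$ and $R_p$ is normal, so $u\in R_p$. Comparing symbols gives $A_p=M_p^\GG$. For $r\in R_p$, the section $\Psi(r)\cdot1$ is invariant, central and has symbol $r^p$.
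\end{proof}

\subsection{Application of Luna's Theorem}

Let $X=\Spec R$. Choose a torus $T\subseteq\GG$ of maximal dimension such that $\Y^T\to X$ is dominant, and let $\LL$ be its centralizer. Let $\Y_1$ be an irreducible component of $\Y^T$ that dominates $X$. It is the vector bundle with fibers $(\m_s^T)^*$ over a component $\B_1$ of $\B^T$. Luna's theorem \cite{Lun} states that $\Y^T/\!\!/N_\GG(T)\to\Y/\!\!/\GG$ is finite. Hence $\Y_1/\!\!/\LL\to X$ is finite and surjective.

The stabilizer of a closed $\LL$-orbit in $\Y_1$ is reductive. If its identity component is not $T$, then it contains a larger torus. There are only countably many conjugacy classes of tori, so by the maximality of $T$ this does not happen over a very general point of $X$. There the closed orbit has the maximal dimension $\dim\LL/T$, and so it is the whole fiber of the quotient map. Thus the generic stabilizer of $\LL/T$ on $\Y_1$ is finite, and
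\begin{equation}\label{eq:dim1}
 \dim X=\dim\Y_1-\dim\LL/T .
\end{equation}

Choose an irreducible subvariety of $\B_1$ whose $\LL$-translates are dense and which meets generic orbits in finite sets. Let $s$ be its generic point and $k$ its function field. We replace $k$ by finite extensions whenever this is needed to define the objects below. Let $\HH$ be the identity component of the stabilizer of $s$ in $\LL$. A generic cocharacter of $T$ defines a grading of $\g_s$, and we write
\[
 \g_s=\g_-\oplus\g_0\oplus\g_+,\qquad \g_0=\g_s^T,
\]
and similarly for $\h_s$ and $\m_s$. The restriction $R\to S_k\m_0$ is injective, and the generic stabilizer of $\HH/T$ on $\m_0^*$ is finite. Moreover, \eqref{eq:dim1} becomes
\begin{equation}\label{eq:dim2}
 \trdeg K=\trdeg k+\dim\m_0-\dim\HH/T ,
\end{equation}
where transcendence degrees are taken over $\C$.

\subsection{A Harish-Chandra Morphism}

Put $\lambda_0=\lambda_s|_{\h_0}+\tr_{\h_-}\ad$ and $M_0=U\g_0/U\g_0(\h_0)_{\lambda_0}$.

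\begin{proposition}\label{prop:HC}
There is a filtered algebra morphism $\iota$ from $A$ to the $\HH$-invariants in $M_0^{\h_0}$ such that $\gr\iota$ is the restriction to $\m_0^*$. In almost all reductions it satisfies $\iota(\Psi(r))=\Psi(r|_{\m_0^*})\cdot1$.
\end{proposition}
\begin{proof}
Filter the Chevalley--Eilenberg complex $\Lambda\g_-\otimes M_s$ by giving $\g_-$ degree one. The associated graded complex is $\Lambda\g_-\otimes S\m_s$ with the Koszul differential of the projection $\g_-\to\m_-$. Its homology is $\Lambda\h_-\otimes S\m_0\otimes S\m_+$. Let $n=\dim\h_-$, and let $\theta$ be the weight of our cocharacter on $\Lambda^n\h_-$. The part of weight $\theta$ of this homology is $\Lambda^n\h_-\otimes S\m_0$, which lies in a single homological degree. Hence the weight $\theta$ part $N$ of $H_n(\g_-,M_s)$ satisfies $\gr N=\Lambda^n\h_-\otimes S\m_0$.

For a basis $x_1,\dots,x_n$ of $\h_-$, the chain $x_1\wedge\dots\wedge x_n\otimes1$ is a cycle. Its class $\omega$ is an eigenvector of $\HH$, and $\h_0$ acts on it by $\lambda_0$. The resulting morphism of $\g_0$-modules $M_0\to N$ is an isomorphism, since it is one on symbols.

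The algebra $A$ acts on $M_s$ from the right and commutes with $\g_s$ and $\HH$. So it acts on $N$, and $\omega\cdot u=\iota(u)\cdot\omega$ defines an algebra morphism $\iota$ as required. On symbols, $u$ acts by multiplication with $\sigma(u)$. A monomial of weight zero that does not lie in $S\m_0$ has a factor in $\m_-$. This identifies $\gr\iota$ with the restriction.

All of this holds in almost all reductions. There $\Psi(r)$ acts on $M_s$ as a central element of $U\g_s$. The elements of $\Psi(\g_-)$ are central in $U\g_-$ and lie in the augmentation ideal, so they act by zero on homology. Only the monomials of $r$ in $S\m_0$ remain. Their action is that of the $p$-center of $U\g_0$, because $\Lambda\g_-$ is a restricted $\g_0$-module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
By Lemma~\ref{lem:algebraic}, there are connected groups $H_0\subseteq G_0\subseteq\GG$ with Lie algebras $\h_0\subseteq\g_0$, and $\lambda_0$ is toral. Both groups are normalized by $\HH$. Put $\widetilde G=\HH\ltimes G_0$ and $\widetilde H=\HH\ltimes H_0$. The connected group $\HH$ fixes the characters of $H_0$, so $\lambda_0$ extends by zero to a toral $\tilde\lambda$ on $\tilde\h$. Then $M_0=U\tilde\g/U\tilde\g\,\tilde\h_{\tilde\lambda}$, and $\iota$ takes values in the $\tilde\h$-invariants.

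Let $N_0$ be the identity component of the kernel of $\widetilde H$ on $\m_0$. It is normal in $\widetilde G$, since $\tilde\g=\tilde\h\oplus\m_0$. Every character of a connected normal subgroup has a multiple that extends to the whole connected group, as one sees in the reductive quotient. Hence there is a toral $\chi\in\tilde\g^*$ that agrees with $\tilde\lambda$ on the Lie algebra of $N_0$. The automorphism $x\mapsto x+\chi(x)$ of $U\tilde\g$ preserves symbols and fixes the $p$-center. Applying it, we may assume that $\tilde\lambda$ vanishes on this Lie algebra.

Now put $G'=\widetilde G/N_0$ and $H'=\widetilde H/N_0$, so that $C=\m_0^*$. For $x\in\h_0$, the element $\varrho_s(x)$ lies in the Lie algebra of $\HH$ and acts on $\m_0$ as $\ad x$. Therefore $H'$ and $\HH/T$ have the same image in $\mathrm{GL}(\m_0)$, and both act with finite kernel. This gives (a). Property (b) follows from \eqref{eq:dim2}, and (c) from Proposition~\ref{prop:HC}.
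\end{proof}

\section{Action Variables}\label{sec:action}

We show that the algebra $A$ of Theorem~\ref{thm:model} satisfies (A2) and (A3). Only the model $(G',H',\lambda')$ is used, so we drop the primes in this section. We regard $K$ as a subfield of $k(C)$.

\subsection{The Classical Side}

Let $f$ be the generic point of $C$. Property (a) says $\g_f\cap\h=0$, i.e. $C$ is transversal to the coadjoint orbit of $f$. Hence $G\cdot C$ is dense in $\g^*$, and the field $I=k(\g^*)^G$ embeds into $k(C)^H$. By Rosenlicht's theorem it has transcendence degree
\[
 r=\trdeg k+\dim\g_f
\]
over $\C$. The Poisson bracket of $k(C)^H$ has rank $\dim\g/\g_f-2\dim\h$, hence corank $r$. Its Poisson center is thus algebraic over $I$. Since $k(C)^H$ is finite over $K$, this Poisson center also contains $F$ and is algebraic over $F$. So $I$ and $F$ have the same algebraic closure.

Being regular, $f$ has a solvable polarization $\p$ over an algebraic closure of $k(C)$, see \cite[1.12.16]{Dix}. The algebraic hull of $\p$ has the same derived algebra and is therefore isotropic. By maximality, $\p$ is the Lie algebra of a connected group $G_\p$. Let $\chi_1,\dots,\chi_m$ be the differentials of a basis of the characters of $G_\p$ that are trivial on $(G_\p\cap H)^0$. Decompose the abelianization of $G_\p$ into a torus and a vector group. Since $f$ vanishes on $\p\cap\h$, we get
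\[
 f|_\p=n+\sum_{i=1}^m a_i^\circ\chi_i ,
\]
where $n$ is the differential of a morphism to the additive group. Extend the $\chi_i$ to elements of $C$, and extend $n$ as $f-\sum_ia_i^\circ\chi_i$. Let $\Omega\supseteq k(C)$ be a finitely generated field over which all these data are defined. With new variables $t,a_1,\dots,a_m$ of degree one, and $\Omega$ in degree zero, put
\begin{equation}\label{eq:family}
 \K=\Omega(t,a_1,\dots,a_m),\qquad \xi=t\,n+\sum_{i=1}^m a_i\chi_i\in C(\K).
\end{equation}
The point $\xi$ specializes to $f$, so it is again generic in $C$. Evaluation at $\xi$ is a graded embedding $k[C]\to\Omega[t,a_1,\dots,a_m]$. From now on we use this embedding to regard $k(C)$, $K$, $F$ and $I$ as subfields of $\K$. As $\xi$ vanishes on $[\p,\p]$, the subalgebra $\p$ is a polarization of $\xi$. In particular, $G_\xi^0\subseteq G_\p$.

After a rational change of basis we may assume that $\chi_1,\dots,\chi_l$ are independent on $\g_\xi$ and that $\chi_{l+1},\dots,\chi_m$ vanish on $\g_\xi$. Let $L$ be the algebraic closure of $F$ in $\K$ and put $E=L\cap\Omega(t)$. Both are graded fields.

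\begin{proposition}\label{prop:A2}
One has $L=E(a_1,\dots,a_l)$ and $Z(R)\subseteq E[a_1,\dots,a_l]$. Thus {\rm(A2)} holds.
\end{proposition}
\begin{proof}
Generic coadjoint orbits are fibers of a rational map given by elements of $I$. So the orbit of $\xi$ contains a point $\xi_1$ defined over the algebraic closure $\overline L$. For $J\in I$ we have $\mathrm dJ(\xi)\in\g_\xi$ and
\[
 \frac{\partial}{\partial a_i}J(\xi)=\chi_i\bigl(\mathrm dJ(\xi)\bigr).
\]
This is zero for $i>l$. For $i\le l$ it lies in $\overline L$, because it can be computed at $\xi_1$, and the characters of $G_{\xi_1}^0$ are defined over $\overline L$.

Next, choose rational cocharacters $\eta_1,\dots,\eta_l$ of $G_\xi^0$ dual to $\chi_1,\dots,\chi_l$. Since $n$ vanishes on tori, $\xi(\mathrm d\eta_i)=a_i$. Every cocharacter of $G_{\xi_1}^0$ is conjugate in this group to one defined over $\overline L$. Hence $a_i\in L$ for $i\le l$.

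We have shown that $L$ is a subfield of $\Omega(t)(a_1,\dots,a_l)$ that contains $a_1,\dots,a_l$ and is stable under the corresponding derivatives. Writing $x\in L$ as a quotient of polynomials gives a linear relation over $\Omega(t)$ between elements $a^\gamma x$ and $a^\gamma$ of $L$. By the Wronskian criterion there is such a relation over $E$. So $x\in E(a_1,\dots,a_l)$. Finally, the elements of $Z(R)$ lie in $L$ and are polynomial in the $a_i$.
\end{proof}

\subsection{The Quantum Side}

Let $V_\xi$ be the $\g_\K$-module induced from the character $\xi|_\p+\frac12\tr_{\g/\p}\ad$ of $\p$. We use Duflo's theorem that over an algebraically closed field of characteristic zero the annihilator of such a twisted induced module is primitive and does not depend on the choice of the solvable polarization \cite[Section~10.3]{Dix}.

Choose a homogeneous transcendence basis $J_1,\dots,J_r$ of $I$ over $\C$. Write $J_j=u_j/v_j$ with homogeneous semi-invariants $u_j,v_j\in S\g$ of the same weight, and let $\hat u_j,\hat v_j\in U\g$ be their symmetrizations. The following consequence of Duflo's theorem goes back to \cite{RV}.

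\begin{lemma}\label{lem:zeta}
There are $\zeta_j\in L$ such that $\hat u_j-\zeta_j\hat v_j$ annihilates $V_\xi$.
\end{lemma}
\begin{proof}
A non-zero semi-invariant does not vanish at $\xi$. The leading part of $\hat v_j\cdot1\in V_\xi$ is the restriction of $v_j$ to $\xi+\p^\perp$, so $\hat v_j$ does not annihilate $V_\xi$. Over $\overline\K$, the fraction $\hat u_j\hat v_j^{-1}$ is central in the ring of fractions of a primitive quotient of $U\g$. It is therefore a scalar $\zeta_j$, see \cite[Section~4.1]{Dix}. This scalar lies in $\K$, as $V_\xi$ is defined over $\K$. By Duflo's theorem it depends only on the orbit of $\xi$. Computing it at $\xi_1$ gives $\zeta_j\in\overline L\cap\K=L$.
\end{proof}

We now pass to almost all reductions. Put
\[
 \U=U\g\otimes_{S\g}\K_p ,
\]
where $S\g=S_{k_p}\g$ acts on $U\g$ via $\Psi$ and on $\K_p$ by evaluation at $\xi$. As in Section~\ref{sec:rational}, we filter $\U$ by giving $1\otimes x$ the degree $p\deg x$. Then $\gr\U=S\g\otimes_{S\g}\gr\K_p$, where the tensor product is taken along the Frobenius of $S\g$.

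\begin{lemma}\label{lem:centerU}
The center of $\U$ is a field of degree $p^r$ over $\K_p$, generated by the elements $z_j=\hat u_j\hat v_j^{-1}$.
\end{lemma}
\begin{proof}
The symbol $v_j$ is invertible in $\gr\U$. Thus $\hat v_j$ is invertible in the finite-dimensional algebra $\U$, and $z_j$ is central with symbol $J_j$.

Regard $\g^*$ as a family over a model of $k$. At $\xi$, the differentials of the $J_j$ are independent and span the annihilator of the Hamiltonian vector fields. Complete the $J_j$ by homogeneous functions $y_i$ to \'etale coordinates. The monomials in these coordinates with exponents less than $p$ form a basis of $\gr\U$, and the Hamiltonian vector fields generate the same module as the $\partial/\partial y_i$. Hence the Poisson center of $\gr\U$ is spanned by the $p^r$ monomials in the $J_j$. It follows that $Z(\U)$ has dimension $p^r$ and is generated by the $z_j$.

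The values $J_j(\xi)$ are $p$-independent in $\K_p$. So $\gr Z(\U)$ is a domain, and $Z(\U)$ is a field.
\end{proof}

Extend \eqref{eq:psi} to $\K_p$ by $\psi(b)=b^p$ for $b\in\Omega_p(t)$ and $\psi(a_i)=a_i^p-a_i$ for all $i\le m$.

\begin{proposition}\label{prop:qU}
There is an embedding $q\colon L_p\to Z(\U)$ with $q(\psi(x))=1\otimes x$ for all $x\in L_p$.
\end{proposition}
\begin{proof}
For $x\in\p$ we have $n(x^{[p]})=0$ and $\chi_i(x^{[p]})=\chi_i(x)^p$, and the twist $\frac12\tr_{\g/\p}\ad$ is toral. Therefore $x^p-x^{[p]}$ acts on the generator of $V_\xi$ by
\[
 \xi'(x)=t^p\,n(x)^p+\sum_{i=1}^m(a_i^p-a_i)\,\chi_i(x)^p .
\]
This formula defines a $p$-semilinear form $\xi'$ on all of $\g_{\K_p}$. By the Poincar\'e--Birkhoff--Witt theorem, $V_\xi$ has a non-zero quotient $\overline V$ on which $x^p-x^{[p]}$ acts by $\xi'(x)$ for all $x$. If $x$ is defined over $k_p$, then $\xi'(x)=\psi(\xi(x))$. Hence $\overline V$ is a $\U$-module on which $1\otimes c$ acts by $\psi(c)$.

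By Lemma~\ref{lem:zeta}, $z_j$ acts on the generator of $\overline V$, and hence on $\overline V$, by the scalar $\zeta_j\in L_p$. With Lemma~\ref{lem:centerU} we obtain an isomorphism of fields
\[
 Z(\U)\longrightarrow\psi(\K_p)(\zeta_1,\dots,\zeta_r)\subseteq\psi(\K_p)\cdot L_p .
\]
Its image has degree $p^r$ over $\psi(\K_p)$. The compositum on the right has degree at most $[L_p:\psi(L_p)]=p^r$. So the image contains $L_p$, and $q$ is the restriction of the inverse map.
\end{proof}

\begin{proposition}\label{prop:A3}
The algebra $A$ satisfies {\rm(A3)}.
\end{proposition}
\begin{proof}
Consider the module $\mathcal M=\U/\U\h_\lambda=(U\g/U\g\,\h_\lambda)\otimes_{k_p[C]}\K_p$ and the algebra $\mathcal E\subseteq\mathcal M$ of the elements annihilated by $\h_\lambda$. The center of $\U$ maps to the center of $\mathcal E$. By property (c), $\iota$ induces a $\K_p$-algebra morphism $Q_\K\to\mathcal E$. It is injective, since $Q_\K$ is a division algebra and $\mathcal M\neq0$.

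The module $\gr\mathcal M$ has rank $p^{\trdeg k+\dim C}$, and the symbols of $\mathcal E$ are annihilated by the vector fields of $\h$. By (a) these are linearly independent, and they span a restricted Lie algebra. Jacobson's theorem on fields of constants and (b) give
\[
 \dim_{\K_p}\mathcal E\le p^{\trdeg k+\dim C-\dim\h}=p^{\dim R}=\dim_{\K_p}Q_\K .
\]
Hence $Q_\K=\mathcal E$. The images of the elements $q(b)$ and $q(a_i)$ from Proposition~\ref{prop:qU} are the solutions required in (A3).
\end{proof}

\section{Comparison of the Centers}\label{sec:comparison}

We can now put the pieces together, using again the notation \eqref{eq:defs}.

\begin{theorem}\label{thm:main}
Let $(G,H)$ be a reductive pair of complex linear algebraic groups and let $\lambda$ be toral. Then there is an algebra isomorphism $\phi\colon Z(\RR)\to Z(\DD_\lambda)$ with $\sigma(\phi(P))=P$ for all homogeneous $P$.
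\end{theorem}
\begin{proof}
Fix $d$ and let $A\subseteq\DD_\lambda$ be as in Theorem~\ref{thm:model}. By Propositions~\ref{prop:A2} and~\ref{prop:A3} it is admissible, so it has a Duflo map by Theorem~\ref{thm:criterion}. We have $A_{\le d}=(\DD_\lambda)_{\le d}$ and $Z(\RR)_{\le d}\subseteq Z(R)$. Thus this map restricts to a Duflo map up to order $d$ for $\DD_\lambda$. The theorem follows from Lemma~\ref{lem:compact}.
\end{proof}

\begin{corollary}
For a reductive pair, the isomorphism class of $Z(\DD_\lambda)$ does not depend on the toral twist $\lambda$. Moreover, $\DD_\lambda$ is commutative if and only if $\RR$ is Poisson commutative, and in this case $\DD_\lambda\cong\RR$.
\end{corollary}

The last case includes the algebraic symmetric pairs, since $[\m,\m]\subseteq\h$ implies that the bracket of $\RR$ vanishes.

\begin{corollary}\label{cor:centralizer}
Let a linear algebraic group $\Sigma$ act by automorphisms on a linear algebraic group $G$. Then $(U\g)^\Sigma$ has a Duflo map. In particular, $Z((U\g)^{\mathfrak k})\cong Z((S\g)^{\mathfrak k})$ for every subalgebra $\mathfrak k\subseteq\g$.
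\end{corollary}
\begin{proof}
The pair $(\Sigma\ltimes G,\Sigma)$ is reductive with $\m=\g$, and its reductions are $(S\g)^\Sigma$ and $(U\g)^\Sigma$. For the second statement, note that $\mathfrak k$ has the same invariants as its algebraic hull.
\end{proof}

\begin{corollary}\label{cor:weyl}
Let $W$ be a symplectic vector space with Weyl algebra $\mathcal W$, and let $\Sigma\subseteq\mathrm{Sp}(W)$ be any subgroup. Then $Z(\mathcal W^\Sigma)\cong Z((SW)^\Sigma)$.
\end{corollary}
\begin{proof}
We may assume that $\Sigma$ is Zariski closed. Corollary~\ref{cor:centralizer}, applied to the Heisenberg algebra $\mathfrak n=W\oplus\C z$, gives an isomorphism
\[
 \phi\colon Z((SW)^\Sigma)[z]\longrightarrow Z((U\mathfrak n)^\Sigma)
\]
with $\phi(z)\in z+\C$. The algebra $U\mathfrak n$ is graded, with $W$ in degree one and $z$ in degree two. Homogenizing the even and the odd part of a central element shows that $Z(\mathcal W^\Sigma)$ is the quotient of the right hand side by $z-1$. The corresponding quotient of the left hand side is $Z((SW)^\Sigma)$.
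\end{proof}

\appendix

\section{A Cayley Map for Linear Algebraic Groups}\label{sec:cayley}

For reductive groups the following lemma is well known, see \cite{KM}, and for unipotent groups one can take the logarithm. We need it in general.

\begin{lemma}\label{lem:cayley}
For every complex linear algebraic group $G$ there is a regular map $\kappa\colon G\to\g$ that is equivariant for conjugation and satisfies $\mathrm d_e\kappa=\mathrm{id}$.
\end{lemma}
\begin{proof}
We may assume that $G$ is connected: in general, average a map for $G^0$ over $G/G^0$ and extend it by zero. Embed $G$ into $\mathrm{GL}_n$, and let $T$ be a maximal torus with weights $\mu_1,\dots,\mu_n$. We look for functions $c_0,\dots,c_{n^2-1},b\in\C[T]$ and a regular map $h\colon T\to\mathfrak t$ such that, for all $i$,
\begin{equation}\label{eq:cayley}
 \sum_jc_j(t)\,\mu_i(t)^jw^j\equiv\mathrm d\mu_i(h(t))+b(t)\log w\pmod{(w-1)^n}.
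\end{equation}
This is a finite homogeneous linear system over $\C[T]$.

It has a solution over the completed local ring at $t=1$. Namely, take $h=\log t$ and $b=1$, and let $\sum_jc_jz^j$ be the remainder of the series $\log z$ under Weierstrass division by $\prod_i(z-\mu_i(t))^n$. Since completion is flat, there is a regular solution that agrees with this one to first order at $t=1$. The Weyl group acts on the solutions and fixes the formal one. After averaging we may thus assume that the $c_j$ are Weyl invariant. They then extend to class functions on $G$ that factor through its reductive quotient. Put
\[
 \kappa(g)=\sum_jc_j(g)\,g^j .
\]
This is an equivariant regular map from $G$ to $\gl_n$.

A generic element of $G$ is conjugate to $tu$, where $t\in T$ and $u$ is a unipotent element of $G$ centralizing $T$. On each weight space, \eqref{eq:cayley} gives $\kappa(tu)=h(t)+b(t)\log u$, which lies in $\g$. Hence $\kappa(G)\subseteq\g$. By the Cayley--Hamilton theorem, the formal solution yields the formal logarithm at the unit. Therefore $\mathrm d_e\kappa=\mathrm{id}$.
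\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} \textsc{Alekseev, A., Meinrenken, E.}: \textit{Lie theory and the Chern--Weil homomorphism}. Ann. Sci. \'Ec. Norm. Sup. \textbf{38} (2005).

\bibitem{BFG} \textsc{Bezrukavnikov, R., Finkelberg, M., Ginzburg, V.}: \textit{Cherednik algebras and Hilbert schemes in characteristic $p$}. Represent. Theory \textbf{10} (2006).

\bibitem{BK} \textsc{Bezrukavnikov, R., Kaledin, D.}: \textit{Fedosov quantization in positive characteristic}. J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{BHW} \textsc{Bordemann, M., Herbig, H.-C., Waldmann, S.}: \textit{BRST cohomology and phase space reduction in deformation quantization}. Commun. Math. Phys. \textbf{210} (2000).

\bibitem{CT} \textsc{Cattaneo, A.~S., Torossian, C.}: \textit{Quantification pour les paires sym\'etriques et diagrammes de Kontsevich}. Ann. Sci. \'Ec. Norm. Sup. \textbf{41} (2008).

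\bibitem{Dix} \textsc{Dixmier, J.}: \textit{Enveloping Algebras}. Graduate Studies in Mathematics 11, Amer. Math. Soc., 1996.

\bibitem{Duf77} \textsc{Duflo, M.}: \textit{Op\'erateurs diff\'erentiels bi-invariants sur un groupe de Lie}. Ann. Sci. \'Ec. Norm. Sup. \textbf{10} (1977).

\bibitem{Duf86} \textsc{Duflo, M.}: Problems in \textit{Open problems in representation theory of Lie groups} (T. Oshima, ed.), Conference on Analysis on Homogeneous Spaces, Katata, 1986.

\bibitem{EKS} \textsc{Esposito, C., Kraft, A., Schnitzer, J.}: \textit{The Strong Homotopy Structure of BRST Reduction}. arXiv:2202.08750.

\bibitem{Gri} \textsc{Grivaux, J.}: \textit{Mod\`eles g\'eom\'etriques attach\'es aux paires r\'eductives}. arXiv:1906.02347.

\bibitem{Kno} \textsc{Knop, F.}: \textit{A Harish-Chandra homomorphism for reductive group actions}. Ann. of Math. \textbf{140} (1994).

\bibitem{Kon} \textsc{Kontsevich, M.}: \textit{Deformation quantization of Poisson manifolds}. Lett. Math. Phys. \textbf{66} (2003).

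\bibitem{Koo} \textsc{Koornwinder, T.~H.}: \textit{Invariant differential operators on nonreductive homogeneous spaces}. arXiv:math/0008116.

\bibitem{KM} \textsc{Kostant, B., Michor, P.~W.}: \textit{The generalized Cayley map from an algebraic group to its Lie algebra}. In: The Orbit Method in Geometry and Physics, Progr. Math. 213, Birkh\"auser, 2003.

\bibitem{Los} \textsc{Losev, I.~V.}: \textit{Lifting central invariants of quantized Hamiltonian actions}. arXiv:0708.0630.

\bibitem{Lun} \textsc{Luna, D.}: \textit{Adh\'erences d'orbite et invariants}. Invent. Math. \textbf{29} (1975).

\bibitem{LR} \textsc{Luna, D., Richardson, R.~W.}: \textit{A generalization of the Chevalley restriction theorem}. Duke Math. J. \textbf{46} (1979).

\bibitem{MST} \textsc{Martin, B., Stewart, D., Topley, L.}: \textit{A proof of the first Kac--Weisfeiler conjecture in large characteristics}. Represent. Theory \textbf{23} (2019).

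\bibitem{Mat} \textsc{Mathieu, O.}: \textit{Bicontinuity of the Dixmier map}. J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem{RV} \textsc{Rentschler, R., Vergne, M.}: \textit{Sur le semi-centre du corps enveloppant d'une alg\`ebre de Lie}. Ann. Sci. \'Ec. Norm. Sup. \textbf{6} (1973).

\bibitem{Rou} \textsc{Rouvi\`ere, F.}: \textit{Espaces sym\'etriques et m\'ethode de Kashiwara--Vergne}. Ann. Sci. \'Ec. Norm. Sup. \textbf{19} (1986).

\bibitem{Ryb} \textsc{Rybnikov, L.~G.}: \textit{Structure of the center of the algebra of invariant differential operators on certain Riemannian homogeneous spaces}. Transform. Groups \textbf{9} (2004).

\bibitem{Ses} \textsc{Seshadri, C.~S.}: \textit{Geometric reductivity over arbitrary base}. Adv. Math. \textbf{26} (1977).

\bibitem{Tor} \textsc{Torossian, C.}: \textit{Op\'erateurs diff\'erentiels invariants sur les espaces sym\'etriques I, II}. J. Funct. Anal. \textbf{117} (1993).

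\bibitem{VV} \textsc{Van den Bergh, M., Van Oystaeyen, F.}: \textit{Lifting maximal orders}. Comm. Algebra \textbf{17} (1989).

\end{thebibliography}

\end{document}
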